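\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
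\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}

\title[Lagrangian mean curvature flow through singularities]{Lagrangian mean curvature flow through singularities in flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stability criteria for the deformed Hermitian--Yang--Mills equation are modeled on the Thomas--Yau conjecture for special Lagrangians. In Joyce's formulation, this conjecture predicts that the Lagrangian mean curvature flow can be continued through its singularities and converges to a special Lagrangian. We prove a weak form of this prediction for flat tori of every dimension. Any Lagrangian which is Hamiltonian isotopic to a flat special Lagrangian torus is the initial value of a Brakke flow that stays Lagrangian and keeps its homology class for all time. If the initial Lagrangian is almost calibrated, then the flow is eventually smooth and converges to the flat torus. The proof uses Bridgeland stability conditions to solve an obstacle problem for the special Lagrangian equation at a subcritical phase.
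\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $T^n$ be a flat torus and $X=T^*T^n$. In orthonormal coordinates we put $z_j=x_j+\ii y_j$ and
\[
\lambda=\sum_j y_j\,dx_j, \quad \omega=-d\lambda, \quad \Omega=dz_1\wedge\cdots\wedge dz_n.
\]
The {\it phase} $\theta$ of an oriented Lagrangian $L\subset X$ is defined by $\Omega|_L=e^{\ii\theta}\,d\Vol_L$. We call $L$ {\it special Lagrangian} if $\theta=0$, and {\it almost calibrated} if $|\theta|<\pi/2$. For the graph of $df$ we use the real valued phase
\begin{equation}\label{phase}
\theta=\sum_{j=1}^n\arctan(\lambda_j),
\end{equation}
where $\lambda_j$ are the eigenvalues of $D^2f$. The transform of Leung--Yau--Zaslow \cite{LYZ00} turns the equation $\theta=\mathrm{const}$ into the deformed Hermitian--Yang--Mills (dHYM) equation on the mirror. It turns the mean curvature flow of graphs, $\p_tf=\theta$, into the line bundle mean curvature flow of \cite{JY17}.

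Thomas--Yau \cite{TY02} conjectured that a stable almost calibrated Lagrangian flows by mean curvature to a special Lagrangian. This led Collins--Jacob--Yau \cite{CJY20} to conjecture a numerical criterion for the dHYM equation. For supercritical phase, Chen \cite{Che21} proved a uniform version of the criterion, and Chu--Lee--Takahashi \cite{CLT24} removed the uniformity and settled the projective case. These results rest on a concavity property which fails below the critical phase. In that range the gradient graph of a viscosity solution need not even be minimal \cite{MS24}.

This paper deals with the original problem. Neves \cite{Nev13} showed that in a Calabi--Yau surface every embedded Lagrangian is Hamiltonian isotopic to one whose flow becomes singular in finite time. Joyce \cite{Joy15} then proposed a flow with surgeries. The following is a special case of his conjectures.

\begin{conj}[\cite{TY02,Joy15}]\label{TYJ}
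Let $L_0$ be Hamiltonian isotopic to a compact embedded special Lagrangian with unobstructed Floer theory. Then the mean curvature flow of $L_0$ can be continued through its singularities, as a flow of Lagrangians, for all time, and it converges to that special Lagrangian.
\end{conj}

For graphs in flat tori, smooth convergence is known under convexity assumptions on the potential \cite{SW02,CCY13,TTW24}. Begley--Moore \cite{BM17} started the flow from certain unions of transverse sheets, and Lotay--Schulze--Sz\'ekelyhidi \cite{LSS22} continued it through neck pinches in dimension two. Ilmanen's elliptic regularization \cite{Ilm94} always gives a weak flow, but this flow is not known to remain Lagrangian. Some global input is needed, since there are Lagrangian homology classes without regular minimizers \cite{Wol05}. For other approaches to the relation between stability and special Lagrangians, see \cite{LiY22,Fan26,Sto26,HKKP26}. We know of no earlier result which continues the flow, as a flow of Lagrangians of dimension $n\geq2$, without assumptions on the singularities.

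We use the following notion. The continuity of $L_t$ prevents the flow from vanishing suddenly.

\begin{dfn}\label{LBF}
A {\rm Lagrangian Brakke flow} is a pair $(\mu_t,L_t)$ such that
\begin{enumerate}
\item $\mu_t$ is an integral Brakke flow, and for a.e.\ $t$ its approximate tangent planes are Lagrangian;
\item $L_t$ is a Lagrangian integral cycle which is weakly continuous in $t$, and $\|L_t\|\leq\mu_t$.
\end{enumerate}
\end{dfn}

Our main result is as follows.

\begin{thm}\label{main}
Let $L_0\subset T^*T^n$ be Hamiltonian isotopic to the zero section, with the induced orientation. Then there is a Lagrangian Brakke flow $(\mu_t,L_t)$, $t\in[0,\infty)$, starting from $(\|L_0\|,L_0)$, with the following properties:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $L_t$ is homologous to $L_0$ and has zero flux: $L_t(\lambda\wedge\alpha)=0$ for every closed $(n-1)$-form $\alpha$.
\item The flow agrees with the smooth mean curvature flow as long as the latter exists and is embedded.
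\item Every sequence $t_j\to\infty$ has a subsequence along which $\mu_{t_j}$ converges to a finite sum of flat tori $T^n\times\{y\}$.
\item If $L_0$ is almost calibrated, or if $\Vol(L_0)<2\Vol(T^n)$, then the flow is smooth for large $t$ and converges smoothly to the zero section. In the almost calibrated case we have $\mu_t=\|L_t\|$ and $|\theta|\leq\max_{L_0}|\theta|$ on $L_t$ for a.e.\ $t$.
\end{enumerate}
\end{thm}

\begin{cor}\label{compact}
Let $P$ be a flat special Lagrangian subtorus of a flat Calabi--Yau torus, and let $L_0$ be Hamiltonian isotopic to $P$. Then there is a Lagrangian Brakke flow starting from $L_0$ and defined for all time. If $L_0$ is almost calibrated, then the flow is eventually smooth and converges smoothly to $P$.
\end{cor}

So for almost calibrated Lagrangians in these classes, Conjecture \ref{TYJ} holds in the sense of Brakke flows. Our results fall short of Joyce's program in several respects. We treat only flat ambient spaces. We do not prove uniqueness, describe the singularities, or define Floer theory for $L_t$. Without the hypotheses of (4), we do not exclude several tori in (3).

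The main step is an existence theorem for special Lagrangian currents. For a current $\Sigma$ and a form $\gamma$ of degree $\dim\Sigma$, let $\Sigma\res\gamma$ be the measure $\varphi\mapsto\Sigma(\varphi\gamma)$.

\begin{thm}\label{obstacle}
Let $B=T^n\times\R^m$ with $m\geq1$, and let $v^-\leq v^+$ be smooth functions on $B$. Assume that $U=\{v^-<v^+\}$ is bounded and that $\overline U\cap\{dv^-=dv^+\}$ has measure zero. Let $G^\pm\subset T^*B$ be the graph of $dv^\pm$ over $U$, with phase $\theta^\pm$ as in \eqref{phase}. Then there is a compactly supported Lagrangian integral cycle $\Gamma$ such that $\Sigma=G^-+\Gamma$ satisfies, for all $a\in(-\pi,0)$,
\begin{equation}\label{star}
\Sigma\res\Im(e^{-\ii a}\Omega)\geq \sin(\theta^--a)\,1_{\{\theta^-\leq a\}}\|G^-\|+\sin(\theta^+-a)\,1_{\{\theta^+>a+\pi\}}\|G^+\|.
\end{equation}
\end{thm}

The right hand side vanishes where $v^-$ is a subsolution and $v^+$ is a supersolution of $\theta=0$. There $\Sigma$ is special Lagrangian. The case $a=-\pi/2$ gives a sharp bound for its mass.

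We describe the proof and its sources. We discretize $v^\pm$ as line bundles on a toric degeneration. After a modification, the inequality $v^-\leq v^+$ gives a morphism whose cone is a torsion complex. We truncate this complex with respect to a Bridgeland stability condition on the special fiber. The truncation replaces Perron's method, and no concavity is needed. Its characteristic cycle, in the spirit of \cite{Mor93,FLTZ11}, is a polyhedral Lagrangian cycle. The key point is that Harder--Narasimhan phases can be localized in $T^*B$ up to boundary terms. This gives \eqref{star} when the mesh tends to zero. We then apply Theorem \ref{obstacle} on $T^n\times\R^m$ and let $m\to\infty$. The limits are Lagrangian translating solitons, to which Ilmanen's method applies.

The idea of obtaining a flow from an elliptic problem in high dimension appears in \cite[Section 6]{Per02}. The stability conditions come from the work of Liu \cite{Liu21} and from the preprints \cite{LMPSZ25,Li26}, on which we rely. Haiden--Katzarkov--Kontsevich--Pandit \cite{HKKP26} regard models over a valuation ring as metrics, transport stability conditions from special to generic fibers, and state a related conjecture for tori. Lemmas \ref{sorting} and \ref{flat} are close to their transport theorem, and go back to Langton \cite{Lan75}.

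The paper is organized as follows. In Section \ref{preliminaries} we collect facts on flows and stability conditions, and we deduce Corollary \ref{compact}. Section \ref{degeneration} sets up the toric degeneration, and Section \ref{localization} proves the localization. In Section \ref{gluing} we glue semistable local models and prove Theorem \ref{obstacle}. Section \ref{product} constructs the translating solitons. We finish the proof of Theorem \ref{main} in Section \ref{completion}.

\section{Preliminaries}\label{preliminaries}
We use the compactness and constancy theorems for currents \cite{Fed69}. A rectifiable current of middle dimension is Lagrangian if and only if it vanishes on all forms $\omega\wedge\gamma$, so this property passes to limits. For such a current, $\Sigma\res\Omega=e^{\ii\theta}\|\Sigma\|$. If this measure is nonnegative, then $\Sigma$ is calibrated \cite{HL82}, hence stationary away from its boundary.

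An integral Brakke flow is a family of Radon measures $\mu_t$ which for a.e.\ $t$ come from integral varifolds with mean curvature $H\in L^2_{\rm loc}$, and which satisfy
\[
\mu_{t_1}(\varphi)-\mu_{t_0}(\varphi)\leq\int_{t_0}^{t_1}\!\!\int\big(-\varphi|H|^2+\nabla\varphi\cdot H\big)\,d\mu_t\,dt \quad (0\leq\varphi\in C_c^2).
\]
We use the following standard facts \cite{Bra78,Ilm94}. The vector $H$ is normal. Shrinking spheres, and hence half-spaces, are barriers. Supports are upper semicontinuous under convergence of flows.

Each Lagrangian Brakke flow that we construct has an additional datum. For a.e.\ $t$, it carries a measure $V_t$ on the bundle of oriented Lagrangian planes which lifts the varifold of $\mu_t$ and whose associated current is $L_t$.

\begin{lem}\label{compactness}
Consider a sequence of such flows on open sets exhausting $X\times\C^k$. Assume that the masses are locally bounded and that the currents are equicontinuous in $t$. Then a subsequence converges to such a flow. If the limit is supported in $X\times P$ for a Lagrangian plane $P\subset\C^k$, then it is, for a.e.\ $t$, the product of $P$ and such a flow in $X$.
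\end{lem}
\begin{proof}
By \cite[7.1]{Ilm94} we may assume that the measures converge for all $t$ to an integral Brakke flow, and that for a.e.\ $t$ the varifolds converge along a further subsequence. We take $V_t$ to be a limit along the latter. The currents subconverge for all $t$ by equicontinuity.

A Lagrangian plane tangent to $X\times P$ contains every $e\in P$. A cycle whose tangent planes contain $e$ is invariant under translation by $e$, by Cartan's formula. Also $\int\p_e\varphi\,d\mu_t=-\int\varphi H\cdot e\,d\mu_t=0$. So $L_t$ is a product for all $t$, and $\mu_t$ is a product for a.e.\ $t$, with integral factors. Multiply by a bump function of integral one on $P$ and project to $X$. Brakke's inequality is preserved because $H\perp P$.
\end{proof}

Let $(Z,\cP)$ be a stability condition \cite{Bri07}. Suppose that $F$ has Harder--Narasimhan (HN) factors $F_j$ of phases $\phi_j$. Put
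\[
\bm(F)=\sum_j|Z(F_j)|,\qquad b_s(F)=\sum_{s<\phi_j\leq s+1}|Z(F_j)|\sin\pi(\phi_j-s).
\]
Thus $b_s(F)$ is the value of $\Im(e^{-\ii\pi s}Z)$ on the zeroth cohomology of $F$ for the heart $\cP(s,s+1]$. By the long exact sequence, $b_s$ is subadditive on exact triangles. It is additive on direct sums, and $b_s(F[1])=b_{s-1}(F)$. Moreover,
\begin{equation}\label{bs}
\sum_{k\in\Z}(-1)^kb_{s+k}=\Im(e^{-\ii\pi s}Z),\qquad \sum_{k\in\Z}b_{s+k}\leq\bm=\frac\pi2\int_\R b_s\,ds.
\end{equation}
In particular $\bm$ is subadditive.

\begin{thm}[{\cite{Liu21}, \cite[Theorem 1.1]{FLZ22}, \cite[Theorems 1.1 and 4.5]{LMPSZ25}}]\label{input}
Let $C$ be a complex elliptic curve, and let $h_j$ be the fiber classes of the projections of $C^M$.
\begin{enumerate}
\item There is a stability condition on $D^b(C^M)$ with central charge $\int e^{-\ii\sum h_j}\ch$. It has the support property for the lattice of the numbers $\int h_{j_1}\cdots h_{j_l}\ch$.
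\item For every numerical stability condition on $C^M$, the skyscraper sheaves are stable of the same phase. For a fixed lattice, this phase and the central charge determine the stability condition.
\end{enumerate}
\end{thm}

Put $\PP=(\PP^1)^M$. For $I\subset\{1,\ldots,M\}$, let $\PP_I$ be the product of the factors in $I$ with fixed general points of the other factors. The next proposition is Li's construction \cite{Li26}, with unequal parameters.

\begin{prop}\label{ambient}
For every $\e_0>0$ there are arbitrarily large numbers $a_0$ with the following property. For all $a\in\R^M$ near $(a_0,\ldots,a_0)$, there is a stability condition on $\PP$ with $Z(F)=\chi(F\otimes\cO(-\ii a))$ such that
\begin{enumerate}
\item the support property holds for $K(\PP)$;
\item tensoring with $\cO(\pm e_j)$ changes phases by less than $\e_0$;
\item line bundles on the $\PP_I$ are semistable, and points have phase $0$.
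\end{enumerate}
\end{prop}
\begin{proof}
By Theorem \ref{input} and Bridgeland's deformation theorem, there is a continuous family $\s_z$ on $C^M$, for $z$ near $(\ii,\ldots,\ii)$, with central charge $\int e^{-\sum z_jh_j}\ch$ and with points of phase $0$. Call $F$ semistable if its direct image under multiplication by $k$ is $\s_z$-semistable. This is a stability condition with parameter $k^2z$ \cite[Lemma 5.3]{Li26}. By uniqueness, tensoring it with $\cO(h_j)$ changes $z$ by $e_j/k^2$. So for large $k$ this changes phases by less than $\e_0/2$.

Uniqueness also gives invariance under $\{\pm1\}^M$. Let $\pi\colon C^M\to\PP$ be the quotient map. Then $\pi^*\pi_*F$ is filtered by images of $F$ under this group, twisted by negative sums of fibers. Such twists do not raise phases \cite[Lemma 2.3]{Li26}. By \cite[Proposition 3.4]{Li26}, the objects with semistable pullback define a stability condition on $\PP$. For $k^2z_j=2\ii a_j-2$ its central charge is $2^M\chi(F\otimes\cO(-\ii a))$. Finally, the pullback of a line bundle on $\PP_I$ is a sum of translates of the image of a skyscraper sheaf under an autoequivalence. It is semistable by Theorem \ref{input} (2).
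\end{proof}

The following lemma is essentially due to Polishchuk \cite{Pol07}.

\begin{lem}\label{induce}
Let $f\colon Y\to\PP$ be finite, and assume $\cP(>\phi)\otimes f_*\cO_Y\subset\cP(>\phi)$ for all $\phi$.
\begin{enumerate}
\item The objects with semistable direct image define a stability condition on $D^b(Y)$.
\item It is preserved by any algebraic action of a complex torus $(\C^*)^r$ through automorphisms of $Y$ and twists by line bundles.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Give $D_{\rm qc}(\PP)$ and $D_{\rm qc}(Y)$ the t-structures generated by $\cP(>\phi)$ and $f^*\cP(>\phi)$. On $D^b(\PP)$ the first one gives the HN truncation. The functor $f_*$ is left t-exact by adjunction and right t-exact by assumption. It is conservative and detects bounded coherent complexes. So HN filtrations lift to $D^b(Y)$, and the required $\Hom$ groups vanish.

(2) We may assume $r=1$. In a family of objects on $\PP$ over a curve, if one member is semistable of phase $\phi$, then the general member has phases in any given neighborhood of $\phi$. This is the open heart property \cite[Propositions 3.3.2 and 5.0.1]{AP06}, applied to a nearby rational stability condition. Let $F\in\cP(\phi)$, and let $A\to g_0F$ be the first HN factor. For general $g$, the nonzero map $gA\to gg_0F$ shows that the phase of $A$ is at most $\phi$. The last factor is treated in the same way.
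\end{proof}

The structure sheaf of a closed subscheme $Y\subset\PP$ has a finite resolution by sums of line bundles, with $\cO_\PP$ in degree zero. So Lemma \ref{induce} applies to any finite list of subschemes once $\e_0$ is small. We always include the $\PP_I$ in the list. Bounds of the next type are called mass-Hom bounds; see \cite{LLL26} for general results.

\begin{lem}\label{massHom}
For each line bundle $\cL$ on $\PP$ we have $\dim H^*(F\otimes\cL)\leq C_\cL\,\bm(F)$.
\end{lem}
\begin{proof}
Proposition \ref{ambient} (1), (2) give $\bm(F\otimes\cL)\leq C_\cL\bm(F)$, so we may assume $\cL=\cO$. The phase of $\cO_{\PP_I}(k)$ is $\pi^{-1}\sum_{j\in I}\arg(k_j-\ii a_j)$, with arguments in $(-\pi,0)$. Indeed this holds modulo $2$, and the triangle for restriction to a divisor $\PP_{I\setminus j}$ fixes the even integer by induction.

We prove the bound on $\PP_I$ by induction on $|I|$. We may assume that $F$ is semistable of phase in $(-1/2,1/2]$. Fix $k$ with all entries large. Comparing phases and using Serre duality, we get $H^i(F(-k))=0$ for $i<0$ and $H^i(F(k))=0$ for $i>0$. The objects $F(\pm k)$ differ from $F$ by boundedly many twists of restrictions to divisors $\PP_{I\setminus j}$. Each of these has mass at most $C\bm(F)$. Hence $\sum_{i\neq0}h^i(F)\leq C\bm(F)$. Since $|\chi(F)|\leq C\bm(F)$ by the support property, $h^0(F)$ is bounded as well.
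\end{proof}

We close this section by deducing the corollary from the main theorem.

\begin{proof}[Proof of Corollary \ref{compact}]
The covering space associated with $\pi_1(P)$ is $T^*P$. The Hamiltonian isotopy lifts, so Theorem \ref{main} applies to a lift of $L_0$. We push the flow forward. The mean curvature of the image is an average of $H$ over the fibers of the covering, so Brakke's inequality is preserved.
\end{proof}

\section{The stability condition on the toric degeneration $\cY$}\label{degeneration}
Put $d=n+m$. Let $\cU$ be the set of the linear forms $x_j$ and $x_j-x_l$ ($j<l$) on $\R^d$. The hyperplanes $\{u=k\}$, with $u\in\cU$ and $k\in\Z$, define a unimodular triangulation $\Delta$. As in \cite{Mum72}, the cones over $\Delta\times\{1\}$ define a regular toric scheme $\cY$ over $\C[[q]]$. Its special fiber is a reduced normal crossing divisor with components $Y_p$, $p\in\Z^d$. For a simplex $\s$, the stratum $Y_\s=\bigcap_{p\in\s}Y_p$ is a smooth projective toric variety of dimension $d-\dim\s$. The torus $\TT=(\C^*)^d$ and the lattice $\Z^d$ act on $\cY$, and the actions commute.

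For $h\colon\Z^d\to\Z$, put $\cO(h)=\cO(\sum h(p)Y_p)$, and extend $h$ linearly over each simplex. We fix the sign of weights so that $\cO(h)$ has weight $dh|_\s$ at the fixed point of a $d$-simplex $\s$. Then ample line bundles correspond to strictly convex functions.

For a sublattice $\Lambda\subset4\Z^d$ of finite index, let $Y_\Lambda$ and $\cY_\Lambda$ be the quotients by $\Lambda$ of the special fiber and of the formal completion of $\cY$. Put $Y=Y_{4\Z^d}$. For $d=1$ this is a cycle of four lines, which we identify with the toric boundary of $\PP^1\times\PP^1$. In general each $u\in\cU$ defines a morphism from $Y$ to this cycle. Let $H_u$ be the pullback of $\cO(1,1)$.

\begin{lem}
The resulting morphism $Y\to\PP=(\PP^1)^{2|\cU|}$ is a closed embedding.
\end{lem}
\begin{proof}
The barycentric coordinates of a $d$-simplex have the form $\pm u+k$. So the map is a closed embedding on each toric chart, before taking quotients. Suppose that two points of the special fiber have the same image in $\PP$. After a translation by $4\Z^d$, their simplices lie in the same face of the unit cubical grid. On this face each $u$ varies by at most $2$. So the two simplices have the same image under every $u$, and hence are equal. The points then lie in one chart, and they coincide. Since $Y$ is proper, the lemma follows.
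\end{proof}

Write $T^n=\R^n/\Lambda_0$. The forms $u^2$ are a basis of the quadratic forms, and every ${\rm GL}_d(\mathbb Q)$-orbit of positive forms is dense. So we can choose oriented linear coordinates on $\R^d$ with two properties: $\Lambda_0\oplus\Z^m$ is commensurable with $\Z^d$, and the metric of $B$ is $\sum a_uu^2$, where the numbers $a_u$, each taken twice, are as in Proposition \ref{ambient}. Here $\e_0$ is small and $a_0$ is large, depending on $d$. We use these coordinates, and the dual coordinates $y$, until the end of Section \ref{gluing}. With $\tau=\ii\sum a_uu^2$, we have
\[
\bigwedge_j\Big(dy_j-\sum_l\tau_{jl}\,dx_l\Big)=c_0\Omega
\]
for a constant $c_0\neq0$. We write $e^{-\tau}$ for the class $\prod H_u^{-\ii a_u}$, and we set
\[
Z(F)=c_0^{-1}\chi(Y_\Lambda,F\otimes e^{-\tau}).
\]

Lemma \ref{induce} gives a stability condition on $Y$ with this central charge, after a shift of all phases. The shift is defined up to an even integer, which will be fixed in Lemma \ref{flat}. The direct image of $\cO_{Y_\Lambda}$ on $Y$ is a sum of flat line bundles, belonging to the torus $\Hom(4\Z^d,\C^*)$. So both parts of Lemma \ref{induce} together give a stability condition on each $Y_\Lambda$. Pullback to a covering preserves semistability.

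Let $\cD_\Lambda$ be the $\TT$-equivariant bounded derived category of $Y_\Lambda$. The stability condition lifts to $\cD_\Lambda$. Indeed, let $A\to F\to A'$ be an HN truncation of an equivariant object. By Lemma \ref{induce} (2), $\Hom^{\leq0}(g^*A,A')=0$ for all $g\in\TT$, and so the same holds for the families over $\TT$ and $\TT^2$. Hence the linearization of $F$ induces a unique one on $A$. By \cite{Ela11}, this makes the triangle equivariant. The same argument works if semistability is tested after tensoring with a fixed line bundle on $Y_\Lambda$.

A {\it model} is a $\TT$-equivariant bounded coherent complex on $\cY_\Lambda$. On each chart it is a graded complex whose weight spaces are perfect over $\C[[q]]$. Let $\iota\colon Y_\Lambda\to\cY_\Lambda$ be the inclusion. For a model $F$, the object $\iota^*F$ is perfect, because $\cY$ is regular.

Put $K=\C((q))$. After inverting $q$, an equivariant sheaf on a chart is just a $K$-vector space. So the generic fiber $F_K$ is a complex of local systems on $\R^d/\Lambda$, that is, a complex of $K[\Lambda]$-modules with finite dimensional cohomology. For two models, $\RHom(F,F')$ is perfect over $\C[[q]]$. Its fibers are $\RHom(\iota^*F,\iota^*F')$ and $\RHom(F_K,F_K')$.

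We call a model $P$ {\it torsion} if $P_K=0$. Then $P$ is an iterated extension of objects $\iota_*A$. There is an exact triangle
\begin{equation}\label{self}
A[1]\to\iota^*\iota_*A\to A,
\end{equation}
so $\iota^*P$ is zero in the Grothendieck group of $\cD_\Lambda$.

\begin{lem}\label{sorting}
Let $P$ be a torsion model and $W=\iota^*P$. Then there is an exact triangle of perfect objects
\[
C^-\to C^+\to W,\qquad C^-\in\cP(\leq0),\quad C^+\in\cP(>0),
\]
such that $\bm(C^\pm)\leq3\bm(W)$.
\end{lem}
\begin{proof}
Write $P$ as an iterated extension of objects of $\iota_*\cP(>0)$ and $\iota_*\cP(\leq0)$. If $A\in\cP(>0)$ and $A'\in\cP(\leq0)$, then $\Hom(A,A')=0$. So by \eqref{self}, every extension $\iota_*A'\to E\to\iota_*A$ is a direct image. Truncating it in $\cD_\Lambda$, we can reverse the order of the two types. After finitely many such moves we get a triangle $P^+\to P\to P^-$, where $P^+$ is built from $\iota_*\cP(>0)$ and $P^-$ from $\iota_*\cP(\leq0)$. Put $C^+=\iota^*P^+$ and $C^-=\iota^*P^-[-1]$. Their phases are as claimed, by \eqref{self}.

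We have $b_s(C^+)=0$ for $s\leq-1$, and $b_s(C^+)\leq b_s(W)$ for $s\geq0$. Since $Z(C^+)=0$, \eqref{bs} gives $b_s(C^+)\leq\sum_{k\geq1}b_{s+k}(W)$ for $-1<s<0$. Integration in $s$ gives $\bm(C^+)\leq2\bm(W)$. The bound for $C^-$ follows.
\end{proof}

\section{The localization and phase measures}\label{localization}
All constants in this section are independent of $\Lambda$. Each $Y_\s$ has a full exceptional collection $\{E_{\s,j}\}$ \cite{Kaw06}. We take it $\TT$-equivariant and compatible with translations of $\s$. By \cite{Ela09}, every equivariant complex $F$ on $Y_\s$ has a filtration with graded pieces $R\Gamma(F\otimes E'_{\s,j})\otimes E_{\s,j}$, for certain fixed $E'_{\s,j}$.

A {\it cell} is an object of $\cD_\Lambda$ obtained from some $E_{\s,j}$ by a shift and a twist by a character $y\in\Z^d$. Its {\it position} is $(p,y)\in\R^d/\Lambda\times\R^d$, where $p$ is a chosen vertex of $\s$. Cells have uniformly bounded mass. An object is {\it $\ell$-cellular} if it is given a filtration with at most $\ell$ steps, whose graded pieces are direct sums of cells with shifts in $[-\ell,\ell]$.

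Cells on disjoint strata are orthogonal. For strata that meet, the groups ${\rm Ext}^k(E_{\s,j},E_{\s',j'})$ with $k$ bounded form a finite list of finite dimensional representations of $\TT$. Hence there is $r_0=r_0(\ell)$ such that
\begin{equation}\label{range}
\Hom(F,F')=\Hom(F,F'[1])=0
\end{equation}
whenever $F$ and $F'$ are $\ell$-cellular and their cells are more than $r_0$ apart.

The sheaf $\cO_{Y_\Lambda}$ is resolved by the complex with terms $\bigoplus_{\dim\s=k}\cO_{Y_\s}$. Tensoring with it and filtering each $F|_{Y_\s}$, we give every perfect $F$ a cellular structure. We use this structure unless another is specified.

\begin{lem}\label{size}
Let $F\in\cD_\Lambda$ be perfect, with phases or cohomological degrees in $[-b,b]$. Then $F$ is $\ell$-cellular and has at most $C\bm(F)$ cells, where $\ell$ and $C$ depend only on $b$.
\end{lem}
\begin{proof}
Suppose that the phases are bounded. By Serre duality on $\PP$, the cohomology groups of any fixed twist of $F$ lie in bounded degrees. So the cohomology sheaves do too, by Beilinson's resolution. By the Auslander--Buchsbaum formula, $F$ then has bounded Tor-amplitude. This bounds the shifts.

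Let $\overline F$ be the direct image of $F$ on $Y$. The number of cells is $\sum\dim H^*(Y,\overline F\otimes E'_{\s,j})$, summed over the finitely many pairs $(\s,j)$ for $Y$. Resolve $E'_{\s,j}$ on $Y$ by sums of line bundles from $\PP$. Only boundedly many terms contribute in the relevant degrees, and Lemma \ref{massHom} applies to each of them.
\end{proof}

Let $Q$ be a set of positions. A {\it cut} of $F$ along $Q$ is a triangle $F'\to F\to F''$ with $F'$ and $F''$ $\ell$-cellular, such that the cells of $F'$ are within distance $\ell$ of $Q$, and those of $F''$ are within distance $\ell$ of $Q^c$. A {\it boundary cell} is a cell within distance $r$ of both $Q$ and $Q^c$, where $r$ is a large constant depending on $\ell$. We write $O(\p)$ for a quantity bounded by a constant times the number of boundary cells of the objects involved. We allow $\ell$ to increase by a bounded amount from one step to the next.

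\begin{lem}\label{cut}
We have the following:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item A cellular object $F$ has a cut along $Q$ which divides its own cells into two groups.
\item For any cut there are triangles $F'''\to F''\to E$ and $F'\oplus F'''\to F\to E$, where $E$ consists of boundary cells. In particular $b_s(F')+b_s(F'')\leq b_s(F)+O(\p)$.
\item The number $b_s(F;Q):=b_s(F')$ is independent of the cut up to $O(\p)$.
\item For a triangle $F_1\to F_2\to F_3$ of cellular objects,
\[
b_s(F_2;Q)\leq b_s(F_1;Q)+b_s(F_3;Q)+O(\p).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $F$ have $k$ steps. We show by induction that $F'$ can be chosen to contain all cells in $Q$, and only cells within distance $kr_0$ of $Q$. Write $F_0\to F\to S'\oplus S''$, where $S'$ is the sum of the cells of the last step which lie in $Q$. Cut $F_0$ along the $r_0$-neighborhood of $Q$. By \eqref{range}, the attaching map $S'[-1]\to F_0$ lifts to $F_0'$. The $3\times3$ lemma gives the required cut.

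(2) Cut $F''$ along the set of points far from $Q$. This gives $F'''\to F''\to E$. The fiber of $F\to E$ is an extension of $F'''$ by $F'$, and it splits by \eqref{range}.

(3) Let $F_j'\to F\to F_j''$ ($j=1,2$) be two cuts. By (1), we may move boundary cells from $F_1'$ to $F_1''$ until $F_1'$ is far from $F_2''$. Then $F_1'\to F$ lifts to $F_2'$. The cone $E$ of the lift is also the fiber of a map $F_1''\to F_2''$. So $E$ has one cellular structure near $Q$ and another near $Q^c$. Using the first, cut $E$ along the set of points far from $Q^c$. We get $E'\to E\to E''$, where $E''$ consists of boundary cells. The second structure shows that $E'\to E$ is zero. So $E$ is a summand of $E''$, and $\bm(E)=O(\p)$.

(4) Cut $F_1$ along $Q$, and $F_2$ along a large neighborhood of $Q$. Then $F_1'\to F_2$ lifts to $F_2'$, and the cone of the lift gives a cut of $F_3$. Now use (3) and the subadditivity of $b_s$.
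\end{proof}

Next we define characteristic cycles. Orient the simplices, giving the $d$-simplices the orientation of $\R^d$. Let $\xi\in K^\TT(Y_\s)$. We claim that there is a unique family of compact integral polyhedral chains $D_\rho(\xi)$, for $\rho\supset\s$, with the following properties. The chain $D_\rho$ has dimension $d-\dim\rho$ and lies in $\rho^\perp+\Z^d$. For $\dim\rho=d$ it is the character of $\xi$ at the point $Y_\rho$, viewed as a $0$-chain. Finally,
\begin{equation}\label{boundary}
\p D_\rho=(-1)^{\dim\rho+1}\sum_{\rho'}[\rho':\rho]\,D_{\rho'},
\end{equation}
where $[\rho':\rho]$ is the incidence number.

Uniqueness holds by descending induction, because a compact chain of top dimension in a vector space is determined by its boundary. For existence we may assume that $\xi$ is a line bundle, since line bundles generate $K^\TT(Y_\s)$ \cite{Mor93}. Then its weights on $Y_\rho$ lie in a single translate of $\rho^\perp$. The right hand side of \eqref{boundary} is a reduced cycle in this affine space, so it is a boundary.

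By uniqueness, $D_\rho(\xi)$ depends only on $\xi|_{Y_\rho}$, and a twist by a character translates it. For perfect $F\in\cD_\Lambda$ we put
\[
\cyc(F)=\sum_\s\s\times D_\s(F|_{Y_\s}).
\]
This is a Lagrangian integral cycle in $\R^d/\Lambda\times\R^d$, and it is additive on triangles. Each cell contributes a chain of bounded mass, within bounded distance of its position. For $\dim\s=k$ we have
\begin{equation}\label{volume}
\int_{\s\times D_\s(\xi)}c_0\Omega=\frac{\det(-\tau|_\s)}{k!}\int_{Y_\s}\ch\xi,
\end{equation}
where the determinant is taken in a lattice basis of the tangent space of $\s$. Indeed, ample line bundles generate $K(Y_\s)$. For such a bundle, $D_\s$ is its polytope, and $\s\times D_\s$ is oriented as a piece of the graph of the subdifferential of a convex function.

\begin{lem}\label{charge}
For perfect $F$, the sum of $Z(S)$ over the cells $S$ in $Q$ equals
\[
(\cyc(F)\res\Omega)(Q)+O(\p).
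\]
\end{lem}
\begin{proof}
Consider families $\xi=(\xi_\s)$ with $\xi_\s\in K(Y_\s)\otimes\C$, where $\s$ runs over $\Delta/4\Z^d$. Put
\[
l_1(\xi)=\sum_\s(-1)^{\dim\s}\chi(Y_\s,\xi_\s e^{-\tau}),\qquad l_2(\xi)=\sum_\s\frac{\det(-\tau|_\s)}{(\dim\s)!}\int_{Y_\s}\ch\xi_\s.
\]
Call $\xi$ {\it compatible} if $\xi_\s|_{Y_\rho}=\xi_\rho$ whenever $\s\subset\rho$. We first show that $l_1=l_2$ on compatible families.

\medskip\noindent
\textbf{Step 1}: Put $\gamma=\ch(\xi e^{-\tau})$, and let $t_p$ be the class of $\cO(Y_p)$ for $p\in\Z^d/4\Z^d$. For a nonconstant monomial $t^\nu$, let $\langle t^\nu\rangle=\int_{Y_p}\gamma\,t^\nu/t_p$, where $t_p$ is any variable occurring in it. This is independent of $p$ by compatibility. The sum $t=\sum t_p$ restricts to zero on each $Y_p$, so $\langle t\cdot t^\nu\rangle=0$. The Todd class of $Y_\s$ is $\prod_{p\notin\s}t_p/(1-e^{-t_p})$. By inclusion and exclusion,
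\[
l_1(\xi)=\Big\langle(1-e^{-t})\prod_p\frac{t_p}{1-e^{-t_p}}\Big\rangle=\langle t\rangle=\sum_p\int_{Y_p}\gamma.
\]

\noindent
\textbf{Step 2}: Put $c(\s)=\int_{Y_\s}\ch\xi_\s$. We have $H_u^2=0$. By Step 1 and the Cauchy--Binet formula, it is enough to prove, for $I\subset\cU$ with $|I|=k$, that
\begin{equation}\label{tropical}
\sum_p\int_{Y_p}\ch(\xi_p)\prod_{u\in I}H_u=\frac1{k!}\sum_{\dim\s=k}c(\s)\det(u_I|_\s)^2,
\end{equation}
where $u_I=(u)_{u\in I}\colon\R^d/4\Z^d\to\R^k/4\Z^k$. The weights $c(\s)$ on the $k$-simplices are balanced \cite{FS97}. So their push-forward under $u_I$, which counts $\s$ with weight $c(\s)|\det(u_I|_\s)|$, has a constant weight $w$ \cite{AR10}. Integrating this weight shows that the right hand side of \eqref{tropical} is $4^kw$.

On the other hand, $u_I(\s)$ lies in a unit cube, so its only lattice points are its vertices. Evaluate $w$ near each of the $4^k$ lattice points of the target. We find that $4^kw$ is the sum over $p$ of the weights of the push-forwards of the stars at $p$. By the projection formula \cite{FS97,AR10}, the term for $p$ is the degree of $\ch_{d-k}(\xi_p)$ over $(\PP^1)^k$ under the toric map defined by $u_I$. This is the term for $p$ on the left hand side of \eqref{tropical}.

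\medskip\noindent
\textbf{Step 3}: Expand each $[F|_{Y_\s}]$ in cells, keep the terms with position in $Q$, forget the characters, and sum over the translates of $\s$ by $4\Z^d$. This gives a family $\xi$. The sum of the $c_0Z(S)$ is $l_1(\xi)$, while $c_0(\cyc(F)\res\Omega)(Q)=l_2(\xi)+O(\p)$ by \eqref{volume}. The restriction of a cell to a smaller stratum is a bounded combination of nearby cells. Hence $\xi_\s|_{Y_\rho}-\xi_\rho=O(\p)$. By Steps 1 and 2, $l_1-l_2$ is a fixed linear function of these differences.
\end{proof}

Now let $N$ run through the factorials, and put $\Lambda_N=N\Lambda_0\oplus N^2\Z^m$. After division by $N$, positions lie in the cotangent bundle of $T^n\times\R^m/N\Z^m$, which converges to $T^*B$. We call a sequence $F=(F_N)$ of perfect objects of $\cD_{\Lambda_N}$ {\it admissible} if its cohomological degrees are bounded, and each compact subset of $T^*B$ contains $O(N^d)$ rescaled cells. All limits in $N$ are taken along a fixed nonprincipal ultrafilter.

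\begin{prop}\label{measures}
To an admissible sequence $F$ one can associate a Lagrangian locally integral cycle $[F]$ and nonnegative Radon measures $\beta_s(F)$, $s\in\R$, on $T^*B$, with the following properties:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $\beta_s$ is subadditive on triangles, and $\beta_s(F[1])=\beta_{s-1}(F)$.
\item $\sum_k(-1)^k\beta_{s+k}(F)=[F]\res\Im(e^{-\ii\pi s}\Omega)$.
\item If $b_s(F_N)=0$ for all $N$, then $\beta_s(F)=0$.
\item Let $\nu$ be the limit of $N^{-d}$ times the counting measure of the rescaled cells. Then $\|[F]\|+\sum_k\beta_{s+k}(F)\leq C\nu$, with $C$ independent of $F$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $[F]$ be the limit of the rescaled cycles $\cyc(F_N)$. Let $Q$ be a half-open cube of side $\lfloor\sqrt N\rfloor$ in $\R^{2d}$, and let $|Q|$ be its volume. Define
\[
\beta_s(F)=\lim_N\frac{1}{N^d|Q|}\sum_{z\in\Z^d/\Lambda_N\times\Z^d}b_s(F_N;z+Q)\,\delta_{z/N}.
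\]
A given cell lies in $|Q|$ of the cubes $z+Q$, and it is a boundary cell for $O(|Q|/\sqrt N)$ of them. So all errors $O(\p)$ disappear in the limit. Then (1) follows from Lemma \ref{cut} (3), (4), and (2) follows from \eqref{bs} and Lemma \ref{charge}. Property (3) follows from Lemma \ref{cut} (2), and (4) from the bound on the mass of a cell.
\end{proof}

\section{Gluing construction}\label{gluing}
A line bundle which approximates a smooth potential may have HN phases quite different from \eqref{phase}. We correct this first for quadratic potentials, and then glue.

Let $S$ be a rational symmetric matrix, and let $\theta(S)$ be the phase \eqref{phase} of the plane $y=Sx$. Put $h_S(p)=\lfloor\frac12S(p,p)\rfloor$. For sufficiently divisible $k$, translation by $k\Z^d$ changes $h_S$ by integral affine functions. So $\cO(h_S)$ descends to a line bundle $\cL_S$ on $\cY_{k\Z^d}$, which in general is not $\TT$-equivariant.

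\begin{lem}\label{flat}
After a shift of all phases by a fixed even integer, the following holds. For each $S$ there is a model $\cF_S$ on $\cY_{k\Z^d}$, with a morphism $\cF_S\to\cO$ whose cone is torsion, such that $\iota^*\cF_S\otimes\cL_S$ is semistable of phase $\theta(S)/\pi$.
\end{lem}
\begin{proof}
\textbf{Step 1}: In this step, phases and masses are measured after tensoring with $\cL_S$. Start with any model $F^0$ whose generic fiber is the trivial module $K$. Given $F^j$, let $A_j\to\iota^*F^j\to A_j'$ be the triangle in which $A_j$ is the first HN factor. Let $F^{j+1}$ be the fiber of $F^j\to\iota_*A_j'$. By \eqref{self} and the octahedral axiom there is a triangle
\[
A_j'\to\iota^*F^{j+1}\to A_j,
\]
and $\iota^*F^{j+1}\to\iota^*F^j$ factors through $A_j$.

Thus the mass does not increase, and the phases stay in the original interval. By the support property, only finitely many phases and central charges occur. The phase of $A_j$ does not increase, so it is eventually constant. From then on $A_{j+1}\to A_j$ is injective, since its kernel would map to $A_j'$. Hence it is an isomorphism for all $j$ beyond some $j_0$.

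Let $\cF$ be the homotopy limit of the $F^j$, taken weight by weight on each chart. The system $\iota^*F^j$ is pro-isomorphic to $A_{j_0}$, so $\iota^*\cF=A_{j_0}$. The weight spaces of $\cF$ are $q$-adically complete. So Nakayama's lemma shows that $\cF$ is coherent, bounded, and compatible with restriction of charts. That is, $\cF$ is a model.

The cone $\cF'$ of $\cF\to F^{j_0}$ has $\iota^*\cF'=A'_{j_0}$. By semicontinuity,
\[
\Hom^{<0}(\cF_K,\cF_K)=0,\qquad\Hom^{\leq0}(\cF_K,\cF'_K)=0.
\]
Also $\cF_K\neq0$, since $A_{j_0}$ has nonzero central charge. Localize at a point of the support of $\cF_K$ in ${\rm Spec}\,K[\Lambda]$. Any two nonzero modules of finite length over a local ring have a nonzero homomorphism. So $\cF_K$ is concentrated in one degree, and $\cF_K'$ in higher degrees. The long exact sequence now shows that $\cF_K\to K$ is an isomorphism. Taking $F^0=\cO$, we obtain $\cF_S$.

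\medskip\noindent
\textbf{Step 2}: Let $\phi(S)$ be the resulting phase. By semicontinuity of $\Hom$, it does not depend on $F^0$. By the identity $l_1=l_2$ in the proof of Lemma \ref{charge}, the central charge $Z(\iota^*\cL_S)$ is the integral of $\Omega$ over one period of $\cyc(\cO(h_S))$. This periodic cycle is homologous to the plane $y=Sx$. Hence $\phi(S)-\theta(S)/\pi$ is an even integer.

On the special fiber, adding the Hessian of $u^2$ to $S$ tensors $\cL_S$ with $H_u^2$ and a flat line bundle. Starting Step 1 from $\cF_S$, we see that this changes $\phi$ by at most $4\e_0$. It changes $\theta$ by $O(1/a_0)$. So the even integer is constant on the lattice spanned by these Hessians, and we normalize it to be zero there.

If $S'-S$ is positive definite, then a theta series gives a nontorsion section of $\cL_{S'}\otimes\cL_S^{-1}$. It yields a nontorsion morphism $\cF_S\otimes\cL_S\to\cF_{S'}\otimes\cL_{S'}$. By semicontinuity, $\phi(S)\leq\phi(S')$. Every $S$ lies between two points of the above lattice at bounded distance from it. Therefore $\phi(S)=\theta(S)/\pi$ for all $S$.
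\end{proof}

Let $v^\pm$ be as in Theorem \ref{obstacle}. We may assume that both have compact support. Fix $\delta>0$. Choose finitely many disjoint small closed cubes in $U\setminus\{dv^-=dv^+\}$, which cover $\overline U$ up to a set of measure $\delta$. Near each cube, replace $v^\pm$ by a rational quadratic polynomial close to its Taylor polynomial, using a cutoff function. If the cubes are small enough, this gives functions $v_\delta^\pm$ which are $\delta$-close to $v^\pm$ in $C^2$. We may also assume that $v_\delta^-<v_\delta^+$ on $U$, that $v_\delta^\pm=v^\pm$ outside $U$, and that $dv_\delta^-\neq dv_\delta^+$ on the cubes. Let $G_\delta^\pm$ be the graphs of $dv_\delta^\pm$, with phases $\theta_\delta^\pm$.

\begin{lem}\label{glued}
There are models $\cG_N^\pm$ on $\cY_{\Lambda_N}$ and morphisms $\cG_N^-\to\cG_N^+$ with the following properties:
\begin{enumerate}\setlength{\itemsep}{1mm}
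\item The cone is torsion, and is supported within bounded distance of $N\overline U$.
\item The sequences $\iota^*\cG^\pm$ are admissible. Over the interiors of the cubes,
\[
\beta_s(\iota^*\cG^\pm)=\sin(\theta_\delta^\pm-\pi s)\,1_{\{0<\theta_\delta^\pm-\pi s<\pi\}}\|G_\delta^\pm\|.
\]
\item Over the rest of $\overline U$, the measure $\sum_k\beta_{s+k}(\iota^*\cG^\pm)$ has mass at most $C\delta$, with $C$ independent of $\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $h^\pm(p)=\lfloor N^2v_\delta^\pm(p/N)\rfloor$. Fix a sign and a cube, and let $S$ be the Hessian on that cube. For large $N$, the function $h^\pm-h_S$ is integral affine on the dilated cube.

Represent the cone of $\cF_S\to\cO$ by a bounded complex $P$ of equivariant sheaves killed by some $q^j$, and pull it back to $\cY_{\Lambda_N}$. Let $D$ be the sum of the $Y_p$ with $p$ in the dilated cube. Let $P_D$ be the termwise quotient $P/\cO(-jD)P$, and let $\cF_{S,D}$ be the fiber of $\cO\to P_D$. This model equals $\cO$ off $D$, and it equals $\cF_S$ off the other components. There are morphisms $\cO(-jD)\to\cF_{S,D}\to\cO$ with torsion cones.

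Define $\cG_N^\pm$ as the tensor product of $\cO(h^\pm)$ with the models $\cF_{S,D}$ of all cubes. For large $N$ we have
\[
\cG_N^-\to\cO(h^-)\to\cO(h^+)\otimes\cO\Big(-\sum jD\Big)\to\cG_N^+.
\]
This proves (1).

Up to translation and twists by characters, the restrictions of $\cG_N^\pm$ to strata have finitely many types, independently of $N$. So there are boundedly many cells over each vertex, and they lie within bounded distance of $NG_\delta^\pm$. These bounds may depend on $\delta$. Hence the sequences are admissible, and the boundaries of the cubes carry no limit measure. The models have rank one, so $[\iota^*\cG^\pm]=G_\delta^\pm$ by the constancy theorem. Off the cubes the model is $\cO(h^\pm)$, whose number of cells per vertex is controlled by the $C^2$ norm of $v^\pm$. This proves (3).

By Proposition \ref{measures} (2), it remains to show that $\beta_s=0$ over the interior of a cube whenever $\theta(S)/\pi\notin(s,s+1)$. Take a box $z+Q$ as in the proof of that proposition, lying well inside the region over the dilated cube. Let $D'$ be the union of the components $Y_p$ over a slightly enlarged projection of the box. In what follows $O(\p)=O(N^{(d-1)/2})$.

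The restriction map $\iota^*\cF_S\to\cF_S|_{D'}$ gives a cut of $\iota^*\cF_S$. Tensor the triangles of Lemma \ref{cut} (2) with $\cL_S$. The twisted cells still have bounded mass, and $b_s(\iota^*\cF_S\otimes\cL_S)=0$. Therefore
\[
b_s(\cG_N^\pm|_{D'})=b_s(\cF_S|_{D'}\otimes\cL_S)=O(\p).
\]
A cut of $\iota^*\cG_N^\pm$ along $z+Q$ also gives a cut of $\cG_N^\pm|_{D'}$. So $b_s(\iota^*\cG_N^\pm;z+Q)=O(\p)$, again by Lemma \ref{cut} (2). Only $O(N^{3d/2})$ such boxes contain cells, and $|Q|$ is comparable to $N^d$. Hence their total contribution to $\beta_s$ is $O(N^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstacle}]
Apply Lemma \ref{sorting} to the cone of $\cG_N^-\to\cG_N^+$. We get triangles $C^-\to C^+\to W$. The object $W$ has $O(N^d)$ cells and bounded phases. So $C^\pm$ have mass $O(N^d)$ and bounded phases. By Lemma \ref{size} they are admissible, with $O(N^d)$ cells in all. Thus $\Gamma_\delta=[C^+]$ has finite mass.

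Let $a=\pi s$ with $-1<s<0$. By Proposition \ref{measures} (3), $\beta_{s+k}(C^+)=0$ for $k<0$, and $\beta_{s+k}(C^-)=0$ for $k>0$. Subadditivity then gives
\[
\beta_{s+1}(C^+)\leq\beta_{s+1}(W),\qquad\beta_{s+k}(C^+)=\beta_{s+k}(W)\quad(k\geq2).
\]
Since $\beta_s(C^+)\geq0$, Proposition \ref{measures} (2) yields
\begin{equation}\label{morse}
\Gamma_\delta\res\Im(e^{-\ii a}\Omega)\geq\sum_{k\geq1}(-1)^k\beta_{s+k}(W).
\end{equation}

The measures $\beta_s(W)$ are supported over $\overline U$. They satisfy $\beta_s(W)\leq\beta_s(\iota^*\cG^+)+\beta_{s-1}(\iota^*\cG^-)$. Equality holds over the cubes, by subadditivity, because the two graphs are disjoint there. So by Lemma \ref{glued}, the right hand side of \eqref{morse} has bounded total variation, and as $\delta\to0$ it converges to
\[
\sin(\theta^+-a)\,1_{\{\theta^+>a+\pi\}}\|G^+\|-\sin(\theta^--a)\,1_{\{\theta^->a\}}\|G^-\|.
\]

Outside a fixed compact set, \eqref{morse} for all $a$ says that $\Gamma_\delta\res\Omega\geq0$. So $\Gamma_\delta$ is stationary there. As its mass is finite, the monotonicity formula shows that its support is compact. Since $H_d(T^*B)=0$, we get $\Gamma_\delta(\Omega)=0$. Now \eqref{morse} for $a=-\pi/4$ and $a=-3\pi/4$ bounds the total variation of $\Gamma_\delta\res\Omega$, which is the mass of $\Gamma_\delta$, independently of $\delta$.

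Let $\Gamma$ be a limit as $\delta\to0$. It has compact support for the same reason. Adding $G^-$ to the limit of \eqref{morse}, we obtain \eqref{star}.
\end{proof}

\section{The special Lagrangian equation on the product space $X\times\C^m$}\label{product}
In this section $L_0\subset X$ is the graph of $df$, with phase $\theta$. We use orthonormal coordinates again. Let $w=w_1+\ii w_2$ be the coordinate on $\C$, and put $C_0=n\pi$.

\begin{prop}\label{translator}
For each $\e>0$ there is a Lagrangian integer rectifiable current $\Sigma_\e$ in $X\times\C$ with the following properties:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item It is supported in $\{w_1\geq0,\ |w_2|\leq C_0\e,\ |y|\leq\max|df|\}$.
\item Its boundary is supported in $L_0\times\{w_1=0\}$, and it has degree one over $T^n\times\{w_1>0\}$.
\item $\Sigma_\e\res(e^{-w/\e}\,\Omega\wedge dw)\geq0$.
\item $\e^{-1}\int e^{-w_1/\e}\,d\|\Sigma_\e\|\leq\Vol(L_0)$.
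\end{enumerate}
\end{prop}
\begin{proof}
Let $m$ be large, and put $R=\e m$ and $c=C_0/m$. Write $\xi+\ii\eta$ for the coordinates of $\C^m$, and $r=|\xi|$. Choose a smooth function $g(r)$ which vanishes for $r\geq R$, satisfies $-cR\leq g'<0$ on $(0,R)$, and satisfies $g'=-cr$ on $[0,R-\delta]$. We arrange that, as $\delta\to0$, the curve $r-\ii g'(r)$, $R-\delta\leq r\leq R$, converges as a current and in length to the segment from $R+\ii cR$ to $R$.

Apply Theorem \ref{obstacle} to $v^\pm=f\pm g$. The graph $G^\pm$ is the product of $L_0$ with
\[
\{\zeta e\mid e\in S^{m-1},\ \zeta=r\pm\ii g'(r)\},
\]
and $\theta^\pm=\theta+(m-1)\arg\zeta+\arg\zeta'$. For $r\leq R-\delta$ we have $\theta^\pm=\theta\mp m\arctan c$, so $\theta^+<0<\theta^-$. Let $\Xi$ be the closure of the part of $G^-\cup G^+$ over $\{r\geq R-\delta\}$, and let $\Sigma^0$ be the restriction of $\Sigma$ to $\Xi^c$. By \eqref{star}, $\Sigma^0$ is special Lagrangian. It has no boundary in $\Xi^c$.

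\medskip\noindent
\textbf{Step 1 (mass)}: We have $\Sigma(\Omega)=G^-(\Omega)$. Using \eqref{star} on $\Xi$ with $a=-\pi/2$, we get
\[
\mathbf M(\Sigma^0)\leq\int_{G^-\cap\{\theta^->-\pi/2\}}\Re\Omega-\int_{G^+\cap\{\theta^+>\pi/2\}}\Re\Omega.
\]
Fix a point of $L_0$, let $\delta\to0$, and then let $m\to\infty$. On the limiting segments write $\zeta=R+\ii\e\varrho$, with $|\varrho|\leq C_0$. Then $(\zeta/R)^m\to e^{\ii\varrho}$ and $\theta^\pm\to\theta+\varrho\pm\pi/2$. Both conditions on the phase become $\varrho>-\theta$.

The curve of $G^-$ runs from $\zeta=0$ to $\varrho=C_0$, and then down to $\varrho=0$. The segment of $G^+$ runs from $\varrho=-C_0$ up to $\varrho=0$. So the two integrals combine into one along a path from $\zeta=0$ to $\varrho=-\theta$. After integration over $S^{m-1}$, the integrand is $|B_R|\Re(e^{\ii\theta}d(\zeta/R)^m)$, where $|B_R|$ is the volume of the ball of radius $R$ in $\R^m$. Hence, for a suitable choice $\delta=\delta(m)\to0$,
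\begin{equation}\label{sharp}
\mathbf M(\Sigma^0)\leq|B_R|\,(\Vol(L_0)+o(1)).
\end{equation}

\noindent
\textbf{Step 2 (symmetry)}: Let $\psi$ be a smooth function with $\psi\leq0$ on $\Xi$, whose Hessian has nonnegative trace on all Lagrangian planes. We claim that $\psi\leq0$ on $\supp\Sigma^0$. Let $\kappa>0$, and let $\varphi$ vanish on $(-\infty,\kappa]$ and have $\varphi'>0$ on $(\kappa,\infty)$. Stationarity for the field $\varphi(\psi)\nabla\psi$ shows that the tangential gradient of $\psi$ vanishes on $\{\psi>\kappa\}$. The Euler field $E$ in the variables $(y,\xi,\eta)$ has tangential divergence at least $m$. So stationarity for $\varphi(\psi)E$ shows that $\{\psi>\kappa\}$ carries no mass. This proves the claim.

It follows that $|\xi|\leq R$, $|\eta|\leq cR=C_0\e$ and $|y|\leq\max|df|$ on $\supp\Sigma^0$. The claim also applies to the traceless Hermitian forms $\pm(\xi_j\eta_l-\xi_l\eta_j)$. So, where $\xi\neq0$, the current lies in the coisotropic submanifold
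\[
X\times\{\zeta e\mid\Re\zeta>0,\ e\in S^{m-1}\}.
\]
Being Lagrangian, it is tangent to the characteristic leaves, which are the orbits of ${\rm SO}(m)$. By Cartan's formula it is invariant off $\Xi$. So it is the product of $S^{m-1}$ with a Lagrangian current $\overline\Sigma_m$ in $X\times\{\Re\zeta>0\}$. The form $\zeta^{m-1}\Omega\wedge d\zeta$ is positive on $\overline\Sigma_m$, and \eqref{sharp} reads
\[
\e^{-1}\int|\zeta/R|^{m-1}\,d\|\overline\Sigma_m\|\leq\Vol(L_0)+o(1).
\]
The compact cycle $\Gamma$ projects to zero in $B$. So $\overline\Sigma_m$ has degree one over $T^n\times(0,R-\delta)$.

\medskip\noindent
\textbf{Step 3 (limit)}: Put $w=R-\zeta$ and reverse the orientation. Then $(\zeta/R)^{m-1}\to e^{-w/\e}$ locally uniformly. The masses are locally bounded, so a subsequence converges in the complement of $L_0\times\{w_1=0,\ |w_2|\leq C_0\e\}$. The limit has the properties (1)--(4).
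\end{proof}

By (3), $\Sigma_\e$ is calibrated with respect to the weight $e^{-w_1/\e}$. So on $\{w_1>0\}$ it has mean curvature $H=-\e^{-1}\p_1^\perp$, where $\p_1=\p/\p w_1$. Hence
\[
\Sigma_\e(t)=\Sigma_\e-(t/\e)\p_1
\]
is a Lagrangian Brakke flow on $\{w_1>-t/\e\}$. Its phase with respect to $\Omega\wedge dw$ is $\vartheta=w_2/\e$. Since it is Lagrangian, $|\nabla^\top\vartheta|=|H|$. The next estimate follows Ilmanen \cite{Ilm94}.

\begin{lem}\label{slab}
For $0\leq a<b$ we have
\[
\|\Sigma_\e\|(a<w_1<b)\leq(b-a+\e)\Vol(L_0),\qquad\int_{w_1>0}|\p_1^\perp|^2\,d\|\Sigma_\e\|\leq\e\Vol(L_0).
\]
\end{lem}
\begin{proof}
Let $A$ and $A^\perp$ be the push-forwards to $(0,\infty)$ of $|\p_1^\top|^2\|\Sigma_\e\|$ and $|\p_1^\perp|^2\|\Sigma_\e\|$ under $w_1$. The first variation for the fields $\varphi(w_1)\p_1$ gives $A^\perp=-\e A'$. So $A$ is a nonincreasing function, and $\|\Sigma_\e\|$ pushes forward to $A-\e A'$. Then
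\[
A(0+)=\e^{-1}\int_0^\infty e^{-w_1/\e}(A-\e A')\leq\Vol(L_0),
\]
and both bounds follow.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{completion}
We first treat graphs, with estimates which will survive a second limit. A {\it weight} is a positive function $\varphi$ with $|\nabla\varphi|+|\nabla^2\varphi|\leq C\varphi$.

Fix $0\leq a<\pi/2$. We need a $2\pi$-periodic $C^2$ function $h\geq0$, which vanishes exactly on $[-a,a]$ modulo $2\pi$, such that
\begin{equation}\label{h}
h+h''\geq0,\qquad(h')^2\leq Ch(h+h'').
\end{equation}
To construct it, take an even continuous function $\psi$ on $[-\pi,\pi]$ which is zero on $[-a,a]$, positive elsewhere, and grows linearly at $\pm a$. Since $a<\pi/2$, we can arrange that $\int_0^\pi\psi(s)\cos s\,ds=0$. Then put $h(\vartheta)=\int_0^\vartheta\psi(s)\sin(\vartheta-s)\,ds$. For a constant $\vartheta_0$, we regard $h(\theta-\vartheta_0)$ as a function on oriented Lagrangian planes, and we denote it again by $h$.

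\begin{prop}\label{graphs}
Let $L_0$ be the graph of $df$. Then there is a Lagrangian Brakke flow on $[0,\infty)$ starting from $L_0$, with bounded support, which has the following properties for every weight $\varphi$:
\begin{enumerate}\setlength{\itemsep}{1mm}
\item $\mu_t(\varphi)\leq e^{Ct}\mu_0(\varphi)$, and $V_t(\varphi h)\leq e^{Ct}V_0(\varphi h)$ for a.e.\ $t$.
\item $|L_{t_1}(\gamma)-L_{t_0}(\gamma)|\leq Ce^{Ct_1}\mu_0(\varphi)\sqrt{t_1-t_0}$ whenever $|d\gamma|\leq\varphi$.
\item $L_{t_1}(\lambda\wedge\alpha)=L_0(\lambda\wedge\alpha)$ if $\supp d\alpha$ does not meet $\supp\mu_t$ for $t\leq t_1$.
\end{enumerate}
Here $C$ depends only on $n$, $h$ and the constant in the definition of a weight.
\end{prop}
\begin{proof}
By Lemma \ref{slab}, the flows $\Sigma_\e(t)$ have locally bounded mass and locally bounded $\iint|H|^2$. For a test form $\gamma$, Cartan's formula gives
\begin{equation}\label{cartan}
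\frac{d}{dt}\Sigma_\e(t)(\gamma)=-\e^{-1}\Sigma_\e(t)(\p_1\lrcorner\,d\gamma),\qquad\Big|\frac{d}{dt}\Sigma_\e(t)(\gamma)\Big|\leq\int|d\gamma||H|.
\end{equation}
So Lemma \ref{compactness} applies on $(0,\infty)$ as $\e\to0$. The limit is supported in $\{w_2=0\}$. Hence it is the product of $\R$ with a flow $(\mu_t,L_t)$ in $X$, and $\mu_t(X)\leq\Vol(L_0)$.

\medskip\noindent
\textbf{Step 1 (initial value)}: By Proposition \ref{translator} (2) and the constancy theorem, $\p\Sigma_\e$ projects to $\pm L_0$ in $X$. Let $\gamma$ be an $n$-form on $X$, and let $\rho(w_1)$ be a bump function of integral one. On the tangent planes of $\Sigma_\e$ we have $|d\gamma|\leq C_\gamma|\p_1^\perp|$. By Stokes' theorem and Lemma \ref{slab},
\[
|\Sigma_\e(t)(\gamma\wedge\rho\,dw_1)-L_0(\gamma)|\leq C_\gamma\int_{w_1\leq t/\e+1}|\p_1^\perp|\,d\|\Sigma_\e\|\leq C_\gamma'\sqrt{t+\e}.
\]
Here any part of $\Sigma_\e$ in $\{w_1=0\}$ has mass $O(\e)$, by Proposition \ref{translator} (4). So $L_t\to L_0$ as $t\to0$. Since $\|L_t\|\leq\mu_t$ and $\mu_t(X)\leq\Vol(L_0)$, it follows that $\mu_t\to\|L_0\|$.

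An oriented varifold with weight $\|L_0\times\R\|$ and current $L_0\times\R$ is the oriented varifold of $L_0\times\R$. So the oriented varifolds of $\Sigma_\e(t)$ converge to the latter when $\e\to0$ and then $t\to0$.

\medskip\noindent
\textbf{Step 2 (weighted estimates)}: Let $\tilde\varphi=\varphi\exp(-\sqrt{1+w_1^2})$. We use it as a test function for $\Sigma_\e(t)$ at times $t\geq t_0>0$. To do so we cut it off at $|w_1|=\e^{-1/2}$, with an error that tends to zero. Brakke's inequality gives
\[
\frac{d}{dt}\int\tilde\varphi\leq\int\tilde\varphi\,(C-|H|^2).
\]
For the test function $\tilde\varphi h(\vartheta-\vartheta_0)$, the first variation formula and \eqref{h} give
\begin{align*}
\frac{d}{dt}\int\tilde\varphi h&\leq-\int\big(\tilde\varphi h|H|^2+\tr_{T\Sigma}\nabla^2(\tilde\varphi h)\big)\\
&\leq\int\tilde\varphi\big(-(h+h'')|H|^2+C|h'||H|+Ch\big)\leq C\int\tilde\varphi h.
\end{align*}
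Integrate from $t_0$, let $\e\to0$, and then let $t_0\to0$ using Step 1. This proves (1). Together with \eqref{cartan} and the Cauchy--Schwarz inequality, it also proves (2).

\medskip\noindent
\textbf{Step 3 (flux)}: Apply \eqref{cartan} to $\lambda\wedge\alpha\wedge\rho\,dw_1$. The derivative is $\pm\e^{-1}$ times the integral of $\rho(\omega\wedge\alpha+\lambda\wedge d\alpha)$. On $\Sigma_\e(t)$ we have $\omega=-dw_1\wedge dw_2$. Moreover, $\rho\,dw_1\wedge dw_2\wedge\alpha$ differs from $\pm w_2\rho\,dw_1\wedge d\alpha$ by an exact form. Since $|w_2|\leq C_0\e$ and $|\p_1^\perp|=\e|H|$, the derivative is bounded by $C_\alpha\int_{\supp d\alpha}\rho\,(1+|H|)$. Its integral over $[t_0,t_1]$ tends to zero with $\e$, by the Cauchy--Schwarz inequality. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{Sik87}, $L_0$ has a generating function. This is a smooth function $S(x,e)$ on $T^n\times\R^k$ with three properties: it equals a nondegenerate quadratic form $Q(e)$ outside a compact set; zero is a regular value of $\p_eS$; and $(x,e)\mapsto(x,\p_xS)$ maps $\{\p_eS=0\}$ diffeomorphically onto $L_0$. Choose a smooth function $\tilde Q$ on $\R^k/\Z^k$ which equals $Q$ near the origin. Put
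\[
f_\delta(x,e)=\delta^{-4}\tilde Q(\delta e)+(S-Q)(x,e/\delta)\quad\text{on }T^n\times\R^k/\delta^{-1}\Z^k.
\]
Let $e^*$ be the variable dual to $e$, and let $P=\{e=0\}\subset\C^k$.

For some $c>0$, within distance $c/\delta$ of $X\times\{0\}$ the graph of $df_\delta$ is given by
\[
y=\p_xS(x,e/\delta),\qquad\p_eS(x,e/\delta)=\delta e^*.
\]
So it converges smoothly on compact sets to $L_0\times P$. In this region its volume growth is polynomial, uniformly in $\delta$. Its total volume is bounded by a power of $1/\delta$.

Apply Proposition \ref{graphs} to $f_\delta$, with a weight comparable to the exponential of minus the distance to $X\times\{0\}$. The weighted initial masses are bounded. By Lemma \ref{compactness}, the flows subconverge to a flow in $X\times\C^k$ starting from $L_0\times P$. Half-spaces are barriers, so $y$ stays bounded and the limit stays in $X\times P$. Hence it is the product of $P$ with a Lagrangian Brakke flow $(\mu_t,L_t)$ starting from $L_0$. We check the four properties.

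\medskip\noindent
(1) The homology class is constant by continuity. Let $\alpha$ be closed on $X$. Let $\rho_0(e)$ be a bump function equal to one near $0$, and let $\rho(e^*)$ be a bump function of integral one. Consider $\alpha\wedge\rho_0\rho\,de_1^*\wedge\cdots\wedge de_k^*$. Its differential is supported away from $X\times P$, with $e$ and $e^*$ bounded. So for small $\delta$ its support misses the flow of $f_\delta$ up to any given time. Proposition \ref{graphs} (3) gives in the limit $L_t(\lambda\wedge\alpha)=L_0(\lambda\wedge\alpha)$. This is zero because $L_0$ is exact.

\medskip\noindent
(2) Let $M_t$ be the smooth embedded flow. By \cite{AS96}, $\supp\mu_t\subset M_t$. So $L_t=M_t$ by the constancy theorem. For a.e.\ $t$ we have $H\in L^2$, and hence $\mu_t=k_t\|M_t\|$ for a constant integer $k_t\geq1$. The mass $k_t\Vol(M_t)$ does not increase, and $\Vol(M_t)$ is continuous. So $k_t$ cannot jump upward, and $k_t=1$. Since $\mu_t\geq\|M_t\|$, monotonicity of the mass gives equality for every $t$.

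\medskip\noindent
(3) We have $\iint|H|^2\leq\Vol(L_0)$. So the flows $\mu_{t_j+t}$ subconverge to a static flow, given by a compactly supported stationary integral varifold. Stationarity for the field $\sum y_j\p_{y_j}$ shows that its tangent planes are horizontal. Stationarity for horizontal fields then shows that it is invariant under translations in $x$. So it is a finite sum of tori $T^n\times\{y\}$.

\medskip\noindent
(4) Suppose that $a=\max_{L_0}|\theta|<\pi/2$. Take $\vartheta_0$ to be the phase of $P$. For the graphs of $df_\delta$, the numbers $V_0(\varphi h)$ tend to zero. By Proposition \ref{graphs} (1), $V_t$ is supported in $\{|\theta|\leq a\}$ for a.e.\ $t$. The two orientations of a plane have phases differing by $\pi$. So no cancellation occurs, and $\mu_t=\|L_t\|$. The same phase bound holds for the limits in (3). So their horizontal planes are positively oriented, and their total multiplicity is the degree of $L_0$, which is one. If instead $\Vol(L_0)<2\Vol(T^n)$, then the total multiplicity is less than two. It is positive by (1), so it is again one.

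In both cases the limit in (3) is a single torus $T^n\times\{y\}$, and $y=0$ because the flux vanishes. Thus the flows $\mu_{t_0+t}$ converge, as $t_0\to\infty$, to the static zero section with multiplicity one. By Brakke's regularity theorem \cite{Bra78,KT14}, the flow is smooth for large $t$ and the convergence is smooth.
\end{proof}

\end{document}
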